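# Minimum Latency and Orienteering Beyond Tree Doubling

Claude

*Autonomous unpublished manuscript*

## Abstract

In general metric spaces, the best known approximation ratios are 3.59 for the *minimum latency problem* (2003) and $2+\epsilon$ for *orienteering* (2008). Both come from finding a good tree and walking around it, which costs a factor of 2. We replace this factor by $1+\ln 2+\epsilon$. For any fixed number of pairs of endpoints, we give a prize-collecting path algorithm that loses this factor on the excess of the paths and nothing on the prizes. From it we obtain deterministic polynomial-time algorithms with ratio 3.05 for minimum latency and $7/4$ for orienteering.

## 1. Introduction

A repairman who leaves his depot with a list of customers may be judged by how long they wait, or by how many he reaches before his shift ends. These two standards lead to the following problems on an $n$-point metric space $(V,d)$.

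> *Minimum latency.* Given a starting point $r$, find a walk from $r$ through all the points that minimizes the sum of their latencies. The *latency* of a point is the distance traveled until it is first reached.
>
> *Orienteering.* Given nonnegative prizes on the points, two points $s,t$ and a budget $L$, find an $s$–$t$ walk of length at most $L$ that collects the largest total prize.

Blum, Chalasani, Coppersmith, Pulleyblank, Raghavan and Sudan [9] gave the first constant ratio for minimum latency, by concatenating prize-collecting tours of geometrically increasing length. Goemans and Kleinberg [17] sharpened the concatenation, and Chaudhuri, Godfrey, Rao and Talwar [13] reached 3.59. Approximation schemes are known for trees and the Euclidean plane [21]. For general metrics, a configuration LP has integrality gap at most 3.03, but its known efficient rounding again gives 3.59 [20]. For orienteering, the ratios 4 [10] and 3 [5] were followed by the $2+\epsilon$ of Chekuri, Korula and Pál [14]. To our knowledge, no published work improves on either 3.59 or $2+\epsilon$.

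The two bounds share an obstacle. One can find a *tree* that is as good as the best path, but the tree must then be doubled. Christofides' parity correction does not apply, because the tree need not span the same points as the optimal path. Prize-collecting TSP does have ratios well below 2 [8, 19], but those guarantees also inflate the penalty for unvisited points. They therefore say little about a path that visits only a small part of the space.

### 1.1. Our Results

A *system* $P$ for pairs $(s_1,t_1),\dots,(s_m,t_m)$ consists of one $s_i$–$t_i$ walk for each $i$. The points $s_i,t_i$ are the *terminals*. We write $\ell(P)$ for the total length, and $\pi(P)$ for the total prize of the points visited, each counted once. With $D=\sum_i d(s_i,t_i)$, the *excess* of $P$ is $\mathrm{ex}(P)=\ell(P)-D$. Throughout, let
$$\rho=1+\ln 2\approx 1.693 .$$

For fixed $m$ and $\epsilon>0$, we find in polynomial time a system $W$ such that
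$$\pi(W)-\mathrm{ex}(W)\;\ge\;\pi(P)-(\rho+\epsilon)\,\mathrm{ex}(P)\qquad\text{for every system }P.$$
This is Theorem 6. It yields a **3.05-approximation for minimum latency** (Section 3.3) and a **7/4-approximation for orienteering** (Section 3.4).

Section 2 identifies a class of walks over which we can optimize exactly. Section 3.1 shows that, for *every* ordering of the points, a system breaks cheaply into one system of this class and closed walks of this class, each attached at its earliest point. Section 3.2 rounds a fractional version of this decomposition, provided the ordering is by decreasing fractional coverage. The ellipsoid method then makes the ordering and the fractional solution agree.

Several ingredients have precedents.

- The dynamic program is in the spirit of Arora [3] and of Traub, Vygen and Zenklusen [22]. It uses distances as coordinates, as in [7]. Dense parts of a tour are split off in [6].
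- The rounding moves spare edges between trees, as in Blauth and Nägele's proof [8] of a packing theorem that goes back to [4]. Sampling and then connecting the missed points appears in [2, 11]. Our use of the ellipsoid method follows [12].
- The excess was introduced in [10] and extended to several legs in [15]. Archer, Levin and Williamson [1] showed that Lagrangian guarantees suffice for latency.

We assume that distances between distinct points are positive integers. Coincident points can be merged and counted with multiplicity. All our algorithms are deterministic. The exponents in their running times are very large constants.

## 2. Exact Solutions

### 2.1. Dissecting a system

A *region* of complexity $h$ is an intersection of at most $h$ balls and complements of balls in $V$. The *strands* of $P$ in a region $X$ are the maximal subwalks of $P$ that stay in $X$. Their total length is $\ell_X(P)$.

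**Definition:** A *dissection of $P$ of width $h$* is a binary tree of regions with root $V$, in which the children of a region partition it. Every region has complexity $h$ and contains at most $h$ strands. The leaves are called *cells*. A cell $X$ is *$\delta$-crowded* if the diameters of its strands sum to at most $\delta\,\ell_X(P)$.

**Lemma 1:** *For every $m$ and $0<\delta<1$ there is an $h$ with the following property. Every system $P$ of at most $m$ walks has a dissection of width $h$ in which the sum of $\ell_X(P)$ is at most $(1+\delta)\,\mathrm{ex}(P)$ over all cells, and at most $\delta\,\mathrm{ex}(P)$ over the cells that are not $\delta$-crowded.*

**Proof:** Let $\Delta_i$ be the diameter of the $i$th walk. We first construct a dissection, of width bounded in terms of $m$ and $\delta$, with
$$\sum_X\ell_X(P)\le(1+\delta/2)\Big(\ell(P)-\sum_i\Delta_i\Big).\tag{1}$$

Let $q_i$ be one point of a farthest pair on the $i$th walk, and put $\phi(v)=(d(q_1,v),\dots,d(q_m,v))$. Draw each edge $uv$ of $P$ as the segment from $\phi(u)$ to $\phi(v)$, and spread mass $d(u,v)$ uniformly over it. This is a point mass if $\phi(u)=\phi(v)$. Along any part of a segment, each coordinate changes by at most the mass of that part.

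Let $M=m(1+2/\delta)$. Call a box with longest side $a$ *heavy* if it contains mass at least $Ma$. Start with a cube containing $\phi(V)$ in its interior. A box is final if it is heavy or contains at most one point of $\phi(V)$. Otherwise we cut it perpendicular to a longest side, within the middle third. By averaging, we can choose the cutting hyperplane to avoid $\phi(V)$ and to meet fewer than $3M$ segments inside the box. The sides shrink, so the process ends.

Each box defines a region of complexity $2m$. Each of its $2m$ faces lies on the initial boundary or in a single earlier cut. Hence at most $6mM$ edges have exactly one end in the region, and it has at most $m+3mM$ strands.

Let $G$ be the mass of the heavy boxes plus the point masses in the other final boxes. Then $\sum_X\ell_X(P)\le G$. Along the $i$th walk, the $i$th coordinate takes every value in $[0,\Delta_i]$. The values it takes in heavy boxes have measure at most $G/M$. So this walk has mass at least $\Delta_i-G/M$ that is not counted in $G$. Thus $G\le\ell(P)-\sum_i\Delta_i+mG/M$, which gives (1).

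The right side of (1) is at most $(1+\delta/2)\,\mathrm{ex}(P)$. Now apply the same construction to the strands of each cell $X$ that is not $\delta$-crowded. By (1), the new cells inside $X$ contain total length at most
$$(1+\delta/2)(1-\delta)\,\ell_X(P)\le(1-\delta/2)\,\ell_X(P).$$
After $O(\delta^{-1}\log(2/\delta))$ such rounds both bounds hold, and the width depends only on $m$ and $\delta$. □

### 2.2. Dynamic programming

Fix $h$. A *task* is a region $X$ of complexity $h$, together with a list of at most $h$ pairs of points of $X$. A *solution* is a system for these pairs that stays in $X$. There are polynomially many tasks.

Suppose some solutions of each task are designated *basic*. A solution is *assembled* if it is basic or arises in the following way. Partition $X$ into two nonempty regions, and take an assembled solution of a task on each. Arrange their walks into sequences, and join consecutive walks by edges.

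**Lemma 2:** *Suppose the basic solutions of each task can be listed in polynomial time. Then for any task we can find in polynomial time*

*(a) an assembled solution maximizing prize minus length;*

*(b) a shortest assembled solution of each attainable prize, if the prizes are polynomially bounded integers.*

*Moreover, let $P$ have a dissection of width $h$. If the strands in each cell are replaced by a basic solution with the same ends, the resulting system is assembled.*

**Proof:** Process the tasks by increasing $|X|$. Each has polynomially many choices of subtasks and arrangement. The joining edges depend only on this choice, and the prizes add because the two regions are disjoint. This gives (a) and (b). The last statement follows by induction up the dissection, ignoring splits with an empty side. □

Call a system *plain* if it is assembled when the basic solutions are those in which every walk has at most two edges. By Lemma 2, we can maximize prize minus length exactly over the plain systems for given pairs.

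## 3. Approximation Algorithms

### 3.1. Reduction to plain systems

Fix $m$ pairs and $0<\delta\le1/10$. Define plain systems using the width given by Lemma 1 for $m$ and $\delta/4$. Let $N$ be the set of nonterminals, and let $\prec$ be any ordering of $V$ with the terminals first. We use two kinds of *columns*.

- A *trunk* is a plain system for the given pairs, together with a set of nonterminals on it, called its *clients*.
- A *loop* is a plain closed walk from a *base* $u$ back to $u$, together with a set of nonterminal clients on it, all later than $u$ in the ordering.

We write $v\in C$ when $v$ is a client of the column $C$. For $y\in[0,1]^N$, define
$$f_\prec(y)=\min\Big\{\sum_C x_C\,\ell(C)\;:\;x\ge0,\quad\sum_{\text{trunks }C}x_C=1,\quad\sum_{C\ni v}x_C=y_v\ \ (v\in N)\Big\}.$$
This program is feasible, using the loops $s_1,v,s_1$. Its dual maximizes $w_0+w\cdot y$ subject to $w(C)\le\ell(C)$ for loops and $w_0+w(C)\le\ell(C)$ for trunks, where $w(C)$ is the sum over clients. Lemma 2(a) separates these constraints, using prizes $\max(w_v,0)$ on the eligible clients. By the ellipsoid method [18], we can therefore compute an optimal $x$ of polynomial support and an optimal dual vertex.

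**Lemma 3:** *Let $P$ be a system, and let $y^P$ indicate the nonterminals it visits. For every ordering, $f_\prec(y^P)\le(1+10\delta)\,\ell(P)$.*

**Proof:** Consider systems $Q$ of at most $m$ walks whose interior points are distinct nonterminals, different from the ends. By shortcutting, we may assume that $P$ is of this kind. A *cover* of $Q$ consists of a plain system with the same ends, carrying some clients, together with some loops. Its client sets must partition the interior points of $Q$. Let $\mathrm{cov}(Q)$ be the least total length of a cover. It suffices to bound $\mathrm{cov}(P)$.

Let $R$ be a subwalk of $Q$ from $a$ to $b$ with at least three edges, and let $u$ be its earliest point under $\prec$. To *pinch* $R$, replace it by $a,u,b$, or by $a,b$ if $u$ is an end. Call the resulting system $Q'$. Let $R^\circ$ be the closed walk from $u$ through the other interior points of $R$ in cyclic order. It has at most as many edges as $R$, and $\ell(R^\circ)\le\ell(R)+\mathrm{diam}(R)$. Its interior points are later than $u$, so a cover of $R^\circ$ consists of valid loops. Therefore
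$$\mathrm{cov}(Q)\le\mathrm{cov}(Q')+\mathrm{cov}(R^\circ).$$

Call $Q$ *thin* if every subwalk $R$ has $\ell(R)\le 3\,\mathrm{diam}(R)/\delta$. We prove two claims by induction on the number of edges, proving the first before the second at each size. Both are trivial when $Q$ has no interior point.

**Claim 1:** If $Q$ is thin, then $\mathrm{cov}(Q)\le(1+4\delta)\,\ell(Q)$.

**Claim 2:** For every $Q$, $\mathrm{cov}(Q)\le(1+10\delta)\,\ell(Q)$.

For Claim 1, take the dissection from Lemma 1. By thinness, a $(\delta/4)$-crowded cell contains no length. So the strands in all the cells have total length at most $\delta\,\ell(Q)$. Pinch every such strand that has at least three edges. What remains is plain and no longer than $Q$. The closed walks have total length at most $2\delta\,\ell(Q)$, and each has fewer edges than $Q$. By Claim 2, they can be covered at total cost at most $4\delta\,\ell(Q)$.

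For Claim 2, we may assume that $Q$ is not thin. Pinch a minimal subwalk $R$ with $\ell(R)>\mathrm{diam}(R)/\delta$. It has more than ten edges, so $Q'$ has fewer edges than $Q$. Any subwalk of $R^\circ$ consists of at most three parts, each a single edge or a proper subwalk of $R$. By minimality, $R^\circ$ is thin. Also,
$$\ell(R^\circ)\le(1+\delta)\,\ell(R),\qquad \ell(Q')\le\ell(Q)-(1-2\delta)\,\ell(R).$$
Apply Claim 1 to $R^\circ$ and Claim 2 to $Q'$, and use $(1+4\delta)(1+\delta)\le(1+10\delta)(1-2\delta)$. □

### 3.2. A $(1+\ln2)$-approximation for prize-collecting paths

Nothing in the program forces the base of a loop to be visited. We can round it nevertheless when $y$ is nonincreasing along the ordering, since every base is then covered at least as much as its clients. Fix a rational $\sigma<1$ slightly larger than $\ln2$.

**Lemma 4:** *Suppose $y\in[0,1]^N$ is nonincreasing along $\prec$. In polynomial time we can list a distribution over systems that visits each $v\in N$ with probability at least $y_v$ and has expected length at most $(1+\sigma)f_\prec(y)$.*

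**Proof:** Take an optimal $x$ of polynomial support, and consider only the columns in its support. Discard loops without clients. Shortcut each column so that it visits only its ends and, once each, its clients. Put $y=1$ on the terminals, and let
$$\gamma_C=\sigma/2\ \text{ for trunks},\qquad\gamma_C=1/2\ \text{ for loops}.$$

We process the points in order. The terminals count as processed from the start. The *links* of a column are the edges obtained by skipping its unprocessed points, and links of different columns are regarded as distinct. A loop is *introduced* just after its base is processed. At that moment it has one link, from the base to itself.

An *outcome* consists of some *chosen* columns, namely one trunk and a set of introduced loops, together with a set of *extra* links. The extra links may belong to any trunks or introduced loops. The graph of the outcome consists of the terminals, the links of the chosen columns and the extra links. Its vertices are called *present*.

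Let $F_v$ be the probability that $v$ is a client of a chosen column, and let $b_v=\sum_{\text{loops }C\ni v}x_C$. We maintain a distribution over outcomes with the following properties.

1. In every outcome, each present point is connected to a terminal.
2. Each processed point $v$ is present with probability at least $y_v$.
3. Each link of a trunk or introduced loop $C$ is extra with probability $\gamma_Cx_C$.
4. A trunk $C$ is chosen with probability $x_C$, and an introduced loop $C$ with probability $\sigma x_C$.
5. Each unprocessed $v$ satisfies $y_v-F_v\le b_v\prod(1-\sigma x_C/y_v)$, where the product is over the introduced loops $C\ni v$.

Initially, choose a trunk according to $x$, and make each link of each trunk extra with the required probability.

*Introducing a loop $C$.* Let $q$ be the probability that its base is present. Every client $v$ is later than the base, so $q\ge y_v\ge x_C$. In each outcome containing the base, choose $C$ with probability $\sigma x_C/q$, and make its link extra with probability $\gamma_Cx_C/q$. If a client has $F_v\le y_v$, then $F_v$ increases by at least
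$$\frac{\sigma x_C}{q}\,(q-F_v)\;\ge\;\frac{\sigma x_C}{y_v}\,(y_v-F_v).$$
All five properties are thus preserved.

*Processing a point $v$.* We may assume $y_v>0$. All loops with client $v$ have already been introduced. Put $z=b_v/y_v$. The function $z2^{-z}$ is concave on $[0,1]$, so it lies below its tangent at $z=1$. Property 5 gives
$$y_v-F_v\;\le\;y_v\,z2^{-z}\;\le\;y_v\Big(\frac z2+\frac{(1-z)\ln2}{2}\Big)\;\le\;\sum_{C\ni v}\gamma_Cx_C.\tag{2}$$

In each column with client $v$, exactly one link $ab$ now splits into $av$ and $vb$. In each outcome, first split these links in the chosen columns. Then split the affected extra links one at a time.

Suppose $v$ is already present when an extra link $ab$ is split. With the terminals identified, the graph is connected. After $ab$ is deleted, $v$ lies in the component of one of its ends, say $a$. The half $vb$ alone then restores connectivity, and we set $av$ aside as a *spare*.

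Each split of an extra link either makes $v$ present or produces a spare. By property 3 and (2),
$$\Pr[v\text{ present}]+\mathbb E[\text{number of spares}]=F_v+\sum_{C\ni v}\gamma_Cx_C\ \ge\ y_v .$$

As long as $v$ is present with probability less than $y_v$, some spare $av$ therefore has positive probability mass left. The point $a$ is present with probability at least $y_a\ge y_v$, so some outcome contains $a$ but not $v$. Add $av$ as an extra link to as much of this outcome as the mass of the spare allows, dividing the outcome in two if necessary. The probability that $v$ is present rises by exactly the mass spent. Each such move exhausts a spare or an outcome lacking $v$.

Once $v$ is present with probability at least $y_v$, return the unused spares to the outcomes they came from. All five properties hold again.

*Size of the distribution.* Properties 2–5 are polynomially many linear constraints on the probabilities of the outcomes, with $0/1$ coefficients. After each trunk link is added, each loop is introduced and each point is processed, we pass to a basic solution of the constraints established so far. This keeps the support and the bit lengths polynomial.

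*The final system.* When all points have been processed, double the extra links. Together with the chosen loops they form Eulerian components. By property 1, each component meets the chosen trunk and can be spliced into it. Each edge of a loop $C$ is used $(\sigma+2\cdot\frac12)x_C$ times in expectation, and each edge of a trunk $(1+2\cdot\frac\sigma2)x_C$ times. Both equal $(1+\sigma)x_C$. □

**Lemma 5:** *For fixed $m$ and $\epsilon>0$, we can find in polynomial time a system $W$ with $\pi(W)-\ell(W)\ge\pi(P)-(\rho+\epsilon)\,\ell(P)$ for every system $P$.*

**Proof:** We may ignore the prizes of the terminals. Choose rational $\sigma$ and $\delta$ with $(1+\sigma)(1+10\delta)\le\rho+\epsilon$. For a target $\tau$, consider the polytope of pairs $(y,z)$ satisfying
$$y\in[0,1]^N,\qquad \pi\cdot y-(1+\sigma)z\ge\tau,\qquad z\ge f_\prec(y)\ \text{ for every ordering }\prec .$$
It is defined by inequalities of polynomial bit length. By Lemma 3, it is nonempty whenever $\tau$ is at most
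$$\tau^*=\max_P\big[\pi(P)-(1+\sigma)(1+10\delta)\,\ell(P)\big].$$

Run the ellipsoid method on this polytope. At a query point $(y,z)$, test the first two conditions. Test the third only for an ordering that sorts $y$ in nonincreasing order. If this test fails, an optimal dual vertex supplies a violated inequality $z\ge w_0+w\cdot y$. If all the tests pass, stop. The best system in the distribution of Lemma 4 then has prize minus length at least $\tau$.

Until we stop, our answers are those of a true separation oracle. So in polynomial time we either obtain such a system or prove that $\tau>\tau^*$. Since $\tau^*$ has a known denominator, binary search completes the proof. □

**Theorem 6:** *For fixed $m$ and $\epsilon>0$, there is a polynomial-time algorithm that, given $m$ pairs and nonnegative prizes, finds a system $W$ with $\pi(W)-\mathrm{ex}(W)\ge\pi(P)-(\rho+\epsilon)\,\mathrm{ex}(P)$ for every system $P$.*

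**Proof:** Take $h$ from Lemma 1 for $m$ and a small $\delta$. Give each task one basic solution, computed by Lemma 5 on its region with accuracy $\delta$, and apply Lemma 2(a). Replacing the strands of $P$ in every cell shows that
$$\pi(W)-\ell(W)\ \ge\ \pi(P)-\ell(P)-(\rho+\delta-1)\sum_X\ell_X(P).$$
The last sum is at most $(1+\delta)\,\mathrm{ex}(P)$. Add $D$ to both sides. □

**Corollary 7:** *Fix $m$ and $\epsilon>0$. Given integer prizes and $k\le\pi(V)$, we can find in polynomial time a random system $W$, taking at most two values, with $\mathbb E\,\pi(W)\ge k$ and*
$$\mathbb E\,\ell(W)\le D+\rho\,\mathrm{ex}(P)+\epsilon\,\ell(P)\qquad\text{for every $P$ with }\pi(P)\ge k.$$
*If $W$ takes two values, the longer one has the larger prize.*

**Proof:** We may assume that $\epsilon<1/2$, and that the direct edges $s_it_i$ collect less than $k$. Then $\ell(P)\ge1$. Theorem 6 with prizes $\lambda\pi$ gives a system $W_\lambda$ with
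$$\mathrm{ex}(W_\lambda)\le(\rho+\epsilon/2)\,\mathrm{ex}(P)+\lambda\,(\pi(W_\lambda)-k).$$
For $\lambda=0$, use the direct edges. If $\lambda$ exceeds twice the length of some system visiting all of $V$, then $W_\lambda$ collects every prize.

Binary search finds two values of $\lambda$, differing by at most $\epsilon/(2\pi(V))$, whose prizes lie on either side of $k$. Mix the two systems so that the expected prize is $k$. The last term above then has expectation at most $\epsilon/2$. If one system is at least as good as the other in both length and prize, use it alone. □

### 3.3. Minimum latency

We concatenate walks from $r$. Closing each walk into a tour could cost its full length, which would bring back the factor of 2. Instead, we traverse the walks in alternating directions.

**Lemma 8:** *Let $W_0,W_1,\dots,W_K$ be walks from $r$, where $W_0$ is trivial and $W_K$ visits every point. Suppose $W_j$ has length $\ell_j$, misses $n_j$ points, and ends at distance $J_j$ from the end of $W_{j-1}$. Then we can construct a walk of total latency at most*
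$$\frac12\sum_{j=1}^K\big[n_{j-1}(\ell_j+J_j)+n_j\ell_j\big].\tag{3}$$

**Proof:** A forward round starts at $r$ and follows $W_j$. A backward round starts at the end of $W_{j-1}$, moves to the end of $W_j$, and follows $W_j$ back to $r$. Alternate the two kinds, choosing the kind of the first round at random.

A point that first appears on $W_k$ has expected latency at most
$$\sum_{j<k}\ell_j+\frac{\ell_k}{2}+\frac12\sum_{j\le k}J_j.\tag{4}$$
Summing over the points gives (3) with $n_j$ replaced by the number of points missed by all of $W_0,\dots,W_j$. This number is at most $n_j$. Take the better of the two choices. □

**Theorem 9:** *There is a polynomial-time 3.05-approximation algorithm for the minimum latency problem in every metric space.*

**Proof:** Fix a small $\delta$, and an $m$ with $(1+\delta)^{1-m}\le\delta$. Give every point unit prize. For each sequence of at most $m+2$ points starting at $r$, and each $k\le n$, apply Corollary 7 to the consecutive pairs. Each resulting system is a walk from $r$. Among all sequences of these polynomially many walks, minimize (3). Each term depends on two consecutive walks, so this is a shortest path problem. It remains to exhibit a good sequence.

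*Waypoints.* Group the points other than $r$ by their latency in an optimal solution, using the intervals $[(1+\delta)^j,(1+\delta)^{j+1})$. Let $q_i$ be the last point of the $i$th nonempty group, and let $T_i$ be its latency. Put $q_0=r$ and $T_0=0$. Define
$$S_i=\sum_{j=1}^{i}d(q_{j-1},q_j),\qquad E_i=T_i-S_i,\qquad \Lambda_i=S_i+\rho E_i,\qquad g_i=\Lambda_i+S_i .$$
Both $S_i$ and $E_i$ are nondecreasing.

View the optimal prefix ending at $q_i$ as a system for the sequence $r,q_{i-m},\dots,q_i$, omitting nonpositive indices. For $i>m$ we have $S_{i-m}\le T_{i-m}\le\delta T_i$. So in all cases this system has $D\ge S_i-\delta T_i$. Corollary 7 therefore supplies a random $r$–$q_i$ walk of expected length at most $(1+2\delta)\Lambda_i$. In expectation, it misses no more points than the prefix.

Take any nondecreasing sequence of indices $i(1),i(2),\dots$ ending with the last group, and draw the corresponding walks independently. The distances $J_j$ are not random, and $\sum_{j\le k}J_j\le S_{i(k)}$. Also $\mathbb E[n_j\ell_j]\le\mathbb E n_j\cdot\mathbb E\ell_j$, because the longer walk misses fewer points.

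So the expectation of (3) is at most its value with each $\ell_j$ replaced by $(1+2\delta)\Lambda_{i(j)}$, and each $n_j$ by the number of points the prefix misses. Distribute this value over the points as in (4). Up to the factor $1+2\delta$, a point of group $i$ is charged at most
$$\sum_{j<k}\Lambda_{i(j)}+\frac{g_{i(k)}}{2},\qquad\text{where $k$ is the first round with }i(k)\ge i.\tag{5}$$

*Choosing the indices.* Interpolate the pairs $(g_i,\Lambda_i)$ linearly to obtain a function $\Lambda(g)$, and continue it with slope 1. All its slopes lie in $[1/2,1]$. Define a clock $\theta(g)$ by
$$d\theta=dg/\Lambda(g).$$
It maps $(0,\infty)$ onto the real line.

Let $c>1$, let $U$ be uniform in $[0,1)$, and define checkpoints $G_j$ by $\theta(G_j)=(j+U)\ln c$ for all integers $j$. At $G_j$, use the largest index $i$ with $g_i\le G_j$. Discard the rounds with index 0, and stop on reaching the last group.

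Fix a group $i$. The sum in (5) runs over checkpoints below $g_i$, so its expectation is at most
$$\frac1{\ln c}\int_{g<g_i}\Lambda\,d\theta=\frac{g_i}{\ln c}.$$
The next checkpoint comes after a further clock time $w$ that is uniform in $[0,\ln c)$. We have $dg/d\theta=\Lambda$ and $d\Lambda/d\theta\le\Lambda$. Hence that checkpoint is at most $g_i+\Lambda_i(e^w-1)$, and
$$\mathbb E\,g_{i(k)}\le S_i+\Lambda_i\,\frac{c-1}{\ln c}.$$
The expectation of (5) is therefore at most
$$\frac{\rho\,(c+1)}{2\ln c}\,E_i+\Big(\frac{c+3}{2\ln c}+\frac12\Big)S_i .$$

For $c=3.83$, both coefficients are below 3.046. Moreover, $E_i+S_i=T_i$ is at most $1+\delta$ times the optimal latency of any point in group $i$. The ratio is thus at most $3.046(1+\delta)(1+2\delta)$, which is below 3.05 for small $\delta$. □

### 3.4. Orienteering

Here the budget is strict, so a mixture of two systems is not an acceptable answer. We resolve the mixture inside each crowded cell, where parts of one system can be attached cheaply to another.

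**Lemma 10:** *Fix $h$ and a sufficiently small $\eta>0$, and let the prizes be polynomially bounded integers. For each task, we can list solutions in polynomial time so that the following hold for every solution $Q$.*

*(a) Some listed solution has prize at least $\pi(Q)$ and length at most $5\,\ell(Q)$.*

*(b) If the diameters of the walks of $Q$ sum to at most $\eta\,\ell(Q)$, then some listed solution has prize at least $\pi(Q)/1.748$ and length at most $(1+O(\sqrt\eta))\,\ell(Q)$. The hidden constant is absolute.*

**Proof:** Guess $k=\pi(Q)$. For (a), identify the terminals to a root and treat prizes as multiplicities. Garg's algorithm [16] finds a rooted tree of prize at least $k$ whose length is at most twice the minimum, and hence at most $2\ell(Q)$. Double it and add the direct edges $s_it_i$.

For (b), the case $\ell(Q)=0$ is covered by (a), so scale to $\ell(Q)=1$. The algorithm needs this scale only within a factor of 2, and guesses it. It also guesses the diameter $\Delta_i$ of each walk.

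Keep only the points in the balls of radius $\Delta_i$ about the $s_i$, and merge intersecting balls into clusters. Every cluster has diameter at most $2\eta$. Some system $Z$ visits all the kept points without changing cluster. Reset all distances between clusters to a single value larger than $\ell(Z)$ and than all other distances. Apply Corollary 7, and replace any output that changes cluster by $Z$.

We obtain systems $W_1,W_2$ with lengths $\ell_1\le\ell_2$ and prizes $k_1,k_2$, and some $\alpha\in[0,1]$, such that
$$(1-\alpha)k_1+\alpha k_2\ge k,\qquad \bar\ell:=(1-\alpha)\ell_1+\alpha\ell_2\le1.695 .$$

We next cut each $W_j$ into closed pieces through terminals. An $s_i$–$t_i$ walk of length at most $\sqrt\eta$ is closed by the edge $t_is_i$. A walk of length $\ell>\sqrt\eta$ is cut, by deleting edges, into at most $2\ell/\sqrt\eta$ parts of length at most $\sqrt\eta$. Each part is closed through $s_i$ at cost at most $4\eta$. Every piece has length $O(\sqrt\eta)$, and their total length is at most $(1+8\sqrt\eta)\ell_j+\eta$.

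Credit each point to one piece, and take pieces in decreasing order of prize per unit length. For any prizes and any $\beta\le\min(1,1/\ell_j)$, some prefix collects a $\beta$ fraction of the prize of $W_j$ with length $\beta\ell_j+O(\sqrt\eta)$. We list the direct edges together with each prefix for $W_1$ or $W_2$. We also list $W_1$ together with each prefix for $W_2$, counting only the prizes that are not on $W_1$.

Let $A$ be the best listed prize within length $1+O(\sqrt\eta)$. Then $k_j\le A\max(1,\ell_j)$. This gives $k\le1.695A$ unless $\ell_1<1<\ell_2$. In that case, put $\beta=(1-\ell_1)/\ell_2$. The second kind of listed solution gives
$$A\ge(1-\beta)k_1+\beta k_2 .$$

If $\alpha\le\beta$, then $k\le A$. Otherwise put $\mu=(1-\alpha)/(1-\beta)$ and $p=\ell_1(1-\ell_1)\le1/4$. We have $k\le\mu[(1-\beta)k_1+\beta k_2]+(1-\mu)k_2$, and so
$$\frac kA\ \le\ \mu+(1-\mu)\ell_2\ =\ \bar\ell+\mu\beta\ell_1\ =\ \bar\ell+\frac{p\,(\ell_2-\bar\ell)}{\ell_2^2-\ell_2+p}\ \le\ \bar\ell+\frac{\ell_2-\bar\ell}{(2\ell_2-1)^2}.$$
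The last expression increases with $\bar\ell$. At $\bar\ell=1.695$, its maximum over $\ell_2$ is $\bar\ell+1/(16\bar\ell-8)<1.748$. □

**Theorem 11:** *There is a polynomial-time $7/4$-approximation algorithm for orienteering in every metric space.*

**Proof:** Fix a small $\delta$ with $1/\delta$ an integer. Guess the largest prize $p$ on an optimal walk, delete the points with larger prizes, and round the prizes down to multiples of $\delta p/n$. This loses at most a $\delta$ fraction of the optimum. After rescaling, the prizes are polynomially bounded integers. Let OPT be the new optimum.

Cut an optimal path into at most $1/\delta$ legs, so that the interior of each leg holds prize at most $\delta\,\mathrm{OPT}$. Guess the ends of the legs, and use them as the pairs. Replace the leg of largest excess by a direct edge. The resulting system $P$ satisfies
$$\pi(P)\ge(1-\delta)\,\mathrm{OPT},\qquad\mathrm{ex}(P)\le(1-\delta)(L-D).$$

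Dissect $P$ by Lemma 1 with parameter $\eta$, and take the lists of Lemma 10 as the basic solutions. Use part (b) in the crowded cells and part (a) in the others. This gives an assembled system with prize at least $\pi(P)/1.748$ and length at most
$$\ell(P)+O(\sqrt\eta)\,\mathrm{ex}(P)+4\eta\,\mathrm{ex}(P).$$
This length is at most $L$ when $\eta$ is a small enough multiple of $\delta^2$. Lemma 2(b) finds a system at least as good, and its legs form an $s$–$t$ walk. Finally, $1.748/(1-\delta)^2<7/4$ for small $\delta$. □

## 4. Conclusion

The ratio 3.59 is the product of 2 for doubling a tree and about 1.8 for concatenation. Theorem 6 lowers the first factor to $1+\ln2$, and Theorem 9 retains nearly all of this gain. We do not know whether Theorem 6 holds with the factor $3/2$ of Christofides' algorithm. We also do not know whether the loss from concatenation can be avoided in general metrics, as it can in trees and in the plane [21].

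Our running times are polynomial but impractical, because of the width in Lemma 1. It remains open whether a simple primal-dual algorithm or a compact linear program achieves the same guarantees.
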